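\documentclass[12pt]{article}

\usepackage[margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{observation}[definition]{Observation}

\newcommand{\W}{\mathcal{W}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\win}{\mathrm{win}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\ans}{\mathrm{ans}}

\title{A Super-Quasi-Polynomial Lower Bound for\\ Unique Sink Orientations with Property~L}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  In a unique sink orientation (USO) of the $n$-cube, every face has exactly one sink. Linear programs, P-matrix linear complementarity problems and simple stochastic games can all be solved by locating the global sink of a USO, and the central question about USOs is how many vertex evaluations this takes. A lower bound of $n^{\Omega(\log n)}$ was recently proved. It leaves room for a quasi-polynomial algorithm, such as the ones now known for simple stochastic games. We show that no such algorithm exists: every randomized or quantum algorithm needs $2^{2^{\Omega(\sqrt{\log n})}}$ vertex evaluations. The hard orientations are acyclic, and they have property~L, as do all their isomorphic copies. Gao, G\"artner and Lamperski established this property for the USOs that come from linear and simple convex quadratic programs, and they asked whether algorithms can exploit it. By our result, property~L on its own yields neither a polynomial nor a quasi-polynomial algorithm.
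\end{abstract}

\section{Introduction}
An orientation of the $n$-cube graph is a \emph{unique sink orientation} (USO) if each face contains exactly one vertex that has no outgoing edge within that face. Stickney and Watson~\cite{SW78} obtained such orientations from P-matrix linear complementarity problems, and Szab\'o and Welzl~\cite{SW01} began to study them in their own right. Linear programs~\cite{GS06} and simple stochastic games~\cite{Lud95} also give rise to USOs. In each case, the global sink encodes the solution.

\paragraph{The query problem.}
An algorithm accesses a USO through \emph{vertex evaluations}: it names a vertex and is told which of the incident edges are outgoing. We count the evaluations that it needs to find the global sink. Szab\'o and Welzl~\cite{SW01} gave a deterministic algorithm with $O(1.61^n)$ evaluations, and they asked whether polynomially many suffice. For acyclic USOs, the Random Facet algorithm makes at most $e^{2\sqrt n}$ evaluations in expectation~\cite{Gar02}, and Hansen and Zwick~\cite{HZ26} have lowered this to $e^{\sqrt{(2+o(1))n}}$.

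\paragraph{Lower bounds.}
For more than twenty years, the record was the $\Omega(n^2/\log n)$ bound of Schurr and Szab\'o~\cite{SS04} for deterministic algorithms. Very recently, Batziou, Fearnley, Hollender and Savani~\cite{BFHS26} proved bounds of $\Omega(n^3/\log n)$ for deterministic and $\Omega(n^2/\log n)$ for randomized algorithms. At the same time, Balig\'acs, Disser and Mosis~\cite{BDM26} answered the question of Szab\'o and Welzl: randomized algorithms need $n^{\Omega(\log n)}$ evaluations, even on acyclic USOs. Their proof proceeds in rounds. Each round multiplies the number of evaluations by about $n^{1/4}$, but it divides by $8$ the outdegree that is guaranteed at the vertices seen by the algorithm. The process therefore ends after $O(\log n)$ rounds.

It was conceivable that a quasi-polynomial bound is the truth. Indeed, simple stochastic games, a standard source of acyclic USOs, have just been shown to be solvable in quasi-polynomial time~\cite{Ope26,SF26}.

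\paragraph{Property~L.}
One may also hope to get around lower bounds by restricting the class of orientations. Gao, G\"artner and Lamperski~\cite{GGL20} attach a small directed graph, the \emph{L-graph}, to every vertex of a USO. It records which dimensions influence which other ones at this vertex. The USO has \emph{property~L} if all these graphs are acyclic. They prove property~L for all \emph{D-cubes}, the USOs that come from symmetric positive definite matrices; this covers the ones from linear programming. Their main open question is whether the property helps in finding the sink. They also point out a possible obstacle, namely that property~L can get lost in passing to an isomorphic copy.

\paragraph{Our contribution: no quasi-polynomial algorithm, even with property~L.}
We prove the following, where logarithms are to base $2$.

\begin{theorem}\label{thm:main}
For every sufficiently large $n$, there is a probability distribution on $n$-cube USOs with the following properties.
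\begin{enumerate}
\item[(i)] Every USO in its support is acyclic, and all its isomorphic copies have property~L.
\item[(ii)] Every randomized or quantum algorithm that makes at most
\[
  2^{2^{\frac15\sqrt{\log n}}}
\]
vertex evaluations outputs the global sink with probability $o(1)$.
\end{enumerate}
Moreover, each of these USOs comes with an objective function that strictly increases along every directed edge, and (ii) remains true if an evaluation also returns the objective value of the vertex.
\end{theorem}

The bound exceeds $2^{(\log n)^C}$ for every constant $C$. Hence, the new algorithms for stochastic games have no counterpart for acyclic USOs, or for their objective functions. The bound is still smaller than $2^{n^{\gamma}}$ for every $\gamma>0$, so we do not close the gap to the known algorithms.

\paragraph{The approach.}
We view cube vertices as tournaments. For each tournament, we compute a ranking of the players, and the outgoing edges are the games won by the lower-ranked player. The ranking depends on $2^m-1$ secret random sets of players that are arranged in a binary search tree with $m$ levels. A vertex evaluation reveals at most one new set, and the sink cannot be found without the last one.

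The sets that are still secret must stay invisible in the answers. This is compatible with the USO property if every level of the tree can recognize, from a small random sample, the evidence on which lower levels have rejected a tournament. Plain sampling shrinks the evidence at every level and allows for only logarithmically many levels. Our main new tool is a way to locate small pieces of evidence through the sample, and then to inspect them in full. If there are too many candidates for this, then their abundance is itself a large piece of evidence, of a slightly weaker kind. The kinds of evidence evolve like a binary counter, and this gives $m=2^{\Omega(\sqrt{\log n})}$ levels.

The general plan of hiding the next stage of the construction from the queries made so far goes back to Schurr and Szab\'o~\cite{SS04}, and randomized versions are in~\cite{BFHS26,BDM26}. Keeping only logarithmically many secrets of a long sequence in use at any time is the idea of Bennett's pebbling strategy~\cite{Ben89}, which has served to prove hardness of local search~\cite{HY20}. We borrow the word \emph{container} from~\cite{BMS15,ST15}. The only earlier result that we use is that property~L implies the USO property~\cite{GGL20}.

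\medskip
In Section~\ref{sec:rank}, we introduce ranking procedures and give a local condition under which they produce acyclic USOs with property~L. Section~\ref{sec:sample} is about samples and containers. The hard orientations are defined in Section~\ref{sec:hard}, and the local condition is verified in Section~\ref{sec:pinned}. Section~\ref{sec:lower} completes the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:outlook} lists open problems.

\section{L-graphs, tournaments and rankings}\label{sec:rank}
We use the notation of~\cite{SW01,GGL20}. The vertices of the $n$-cube are the subsets of $[n]=\{1,\ldots,n\}$, and $\oplus$ denotes symmetric difference. An orientation is given by its \emph{outmap} $\phi$, where $j\in\phi(V)$ means that the edge between $V$ and $V\oplus\{j\}$ leaves $V$. A function $\phi:2^{[n]}\to2^{[n]}$ is an outmap if and only if $j\in\phi(V)\oplus\phi(V\oplus\{j\})$ for all $V$ and $j$.

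\begin{definition}
The \emph{full L-graph} of a vertex $V$ is the directed graph on $[n]$ that has an arc $(i,j)$, $i\neq j$, whenever $j\in\phi(V)\oplus\phi(V\oplus\{i\})$. The \emph{L-graph} of $V$ is its subgraph induced by $[n]\setminus V$. An orientation has \emph{property~L} if all its L-graphs are acyclic.
\end{definition}

Every cube orientation with property~L is a USO~\cite[Theorem~7]{GGL20}. (For full L-graphs, this is a theorem of Shih and Dong on Boolean networks~\cite{SD05}.) A cube automorphism maps the full L-graph of a vertex to that of its image, up to renaming dimensions. Together, this gives

\begin{observation}\label{obs:full}
If all full L-graphs of a cube orientation are acyclic, then it is a USO, and all its isomorphic copies have property~L.
\end{observation}

From now on, let $P$ be an ordered set of $N\geq2$ \emph{players}, and let $n=\binom N2$. We identify the dimensions with the pairs of players and call them \emph{games}. A vertex $V$ is then a \emph{tournament}: the games in $V$ are won by the larger of the two players, and all other games by the smaller one. Moving along an edge reverses the result of one game.

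\begin{definition}\label{def:procedure}
A \emph{ranking procedure} is a finite rooted tree with two kinds of inner nodes.
\begin{itemize}
\item A \emph{ranking step} names a player $u$ who has not been named at an ancestor. It has one child for each possible outcome of the games between $u$ and the other players not named so far.
\item A \emph{test} specifies an arbitrary set of tournaments. It has two children, one for the tournaments in the set (they \emph{pass}) and one for the others (they \emph{fail}).
\end{itemize}
On every path from the root to a leaf, all players must be named.
\end{definition}

A tournament $V$ determines such a path, its \emph{run}. The order in which the run names the players is the \emph{ranking} of $V$. A game is an \emph{upset} if it is won by the player who is ranked later, and we set
\begin{equation}\label{eq:outmap}
  \phi(V)=\{j: \text{game $j$ of $V$ is an upset in the ranking of $V$}\}.
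\end{equation}
The \emph{record} $\rec(u)$ of a player is the number of games that $u$ wins against players ranked later. It is known as soon as $u$ is ranked. Let the $i$-th \emph{digit} $z_i\in\{0,\ldots,N-1\}$ of the run be $\rec(u)$ if its $i$-th node ranks $u$, and $1$ or $0$ if this node is a test that is passed or failed, respectively. The \emph{objective value} of $V$ is $f(V)=\sum_i z_iN^{-i}$.

Tests may look at games that no ranking step has seen yet, so in general, (\ref{eq:outmap}) is not even an outmap. The following condition says that near the boundary of a test, the decisive game is always oriented towards passing. We call $V$ and $V'$ \emph{close} if $|V\oplus V'|\leq2$.

\begin{definition}\label{def:pinned}
A test is \emph{pinned} if the following holds. Suppose that the runs of $V$ and $V\oplus\{j\}$ both reach the test, that $V$ passes, and that $V\oplus\{j\}$ fails. Let $u$ be the winner and $w$ the loser of game $j$ in $V$. Then $u$ precedes $w$ in the ranking of every $V'$ that is close to $V$ and reaches the test.
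\end{definition}

\begin{theorem}\label{thm:procedure}
Suppose that all tests of a ranking procedure are pinned. Then $\phi$ is the outmap of a USO, and all its isomorphic copies have property~L. The function $f$ strictly increases along every directed edge; in particular, the USO is acyclic.
\end{theorem}

\begin{proof}
The runs of $V$ and $V\oplus\{j\}$ part at some node $\rho(V,j)$, at the latest when the first player of game $j$ is ranked. We claim:
\begin{quote}
($\ast$) All $V'$ with $|V\oplus V'|\leq1$ that reach $\rho(V,j)$ rank the two players of $j$ in the same order.
\end{quote}
If $\rho(V,j)$ is a ranking step, then it looks at game $j$, so it ranks one of the two players while the other one is still unranked. If $\rho(V,j)$ is a test, then ($\ast$) follows from Definition~\ref{def:pinned}, as $V'$ is close to both $V$ and $V\oplus\{j\}$.

By ($\ast$), game $j$ is an upset in exactly one of $V$ and $V\oplus\{j\}$, so $\phi$ is an outmap. If $(i,j)$ is an arc of the full L-graph of $V$, then $V$ and $V\oplus\{i\}$ rank the players of $j$ differently. By ($\ast$), the run of $V\oplus\{i\}$ does not reach $\rho(V,j)$, so $\rho(V,i)$ comes strictly before $\rho(V,j)$ on the run of $V$. Hence, the full L-graph of $V$ is acyclic, and Observation~\ref{obs:full} applies.

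Finally, let $j\in\phi(V)$. The runs of $V$ and $V\oplus\{j\}$ have the same digits before $\rho(V,j)$. If this node is a ranking step, then its player loses game $j$ in $V$ and wins it in $V\oplus\{j\}$. If it is a test, then $V\oplus\{j\}$ is the one that passes, since by Definition~\ref{def:pinned}, game $j$ is not an upset in the passing tournament. In both cases, $V\oplus\{j\}$ has the larger digit at $\rho(V,j)$, and $f(V\oplus\{j\})>f(V)$ follows.
\end{proof}

\section{Samples and containers}\label{sec:sample}
This section is only about sets of players. We fix an integer $d\geq6$ and put
\begin{equation}\label{eq:parameters}
  M=2^d,\qquad m=M-1,\qquad N=M^{12d},\qquad c=N/M^4,\qquad \eps=e^{-3M}.
\end{equation}
We call a set of players \emph{small} if it has at most $c$ elements, and \emph{large} otherwise. A family of sets is \emph{monotone} if it is closed under taking supersets. A map $h$ is monotone if $W\subseteq W'$ implies $h(W)\subseteq h(W')$.

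\begin{lemma}\label{lem:containers}
There are monotone families $\W_0\subseteq\W_1\subseteq\cdots\subseteq\W_m\subseteq2^P$, monotone maps $h_1,\ldots,h_m:2^P\to2^P$, and a random set $S\subseteq P$ that is always small, such that the following statements hold for all $W\subseteq P$ and $\ell\in[m]$.
\begin{enumerate}
\item[(i)] If $|W|\geq N/2$, then $W\in\W_0$. Moreover, $\emptyset\notin\W_m$.
\item[(ii)] If $h_\ell(W)$ is large, then $W\in\W_\ell$.
\item[(iii)] If $W\in\W_{\ell-1}$, then $W\cap h_\ell(W\cap S)\in\W_{\ell-1}$ with probability at least $1-\eps$.
\end{enumerate}
\end{lemma}

We call $S$ a \emph{sample} and $h_\ell(W\cap S)$ a \emph{container}. To read the lemma, think of an unknown set $W\in\W_{\ell-1}$ of weak players. We inspect the sample and compute the container. If the container is small, we can afford to inspect it as well, and we are likely to find a member of $\W_{\ell-1}$ in it. If it is large, then the sample already holds a member of $\W_\ell$. The point is that $m$ is much larger than any power of $\log N=12d^2$.

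\begin{proof}
Let $s=M^{12}$ and $g=3M^6$. We identify $P$ with the leaves of a complete $s$-ary tree whose leaves have height $0$ and whose root has height $d$. Every inner node selects $s/M^5$ of its children uniformly at random, and $S$ consists of the leaves that lie in the subtree of some selected node. Then $|S|\leq dN/M^5\leq c$.

Write $a\in\{0,\ldots,m\}$ in binary as $a_1a_2\ldots a_d$, where $a_1$ is the most significant bit. Given $W$, we define the \emph{$a$-marked} nodes from the bottom up. A leaf is $a$-marked if it is in $W$. A node of height $y\geq1$ is $a$-marked if the number of its $a$-marked children is at least
\[
  \begin{cases} g, & \text{if } a_y=0,\\ 1, & \text{if } a_y=1.\end{cases}
\]
An unmarked node has fewer than $g$ marked children. From one height to the next, the fraction of $a$-marked nodes therefore drops by at most $g/s$. Since $dg/s=3d/M^6\leq M^{-5}$, we get:
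\begin{quote}
($\ast\ast$) If the fraction of $a$-marked nodes exceeds $M^{-5}$ at some height, then the root is $a$-marked.
\end{quote}
Let $\W_\ell$ consist of the sets $W$ for which the root is $a$-marked for some $a\leq\ell$. These families are monotone and nested. Statement (i) follows from ($\ast\ast$), and from the fact that $W=\emptyset$ marks nothing.

For $a<m$, let $y(a)$ be the largest index $y$ with $a_y=0$. The numbers $a$ and $a+1$ have the same bits before position $y(a)$, and $a+1$ has bit $1$ at this position. Hence, a node of height $y(a)$ is $(a+1)$-marked if and only if it has an $a$-marked child. Let $C_a(W)$ be the set of all leaves below the $(a+1)$-marked nodes of height $y(a)$, and define the monotone map
\[
  h_\ell(W)=C_0(W)\cup\cdots\cup C_{\ell-1}(W).
\]
If $h_\ell(W)$ is large, then $|C_a(W)|>c/m>N/M^5$ for some $a<\ell$. By ($\ast\ast$), the root is $(a+1)$-marked, and this proves (ii).

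For (iii), let the root be $a$-marked for $W$, where $a\leq\ell-1$. Then some node $v$ of height $y(a)$ is $a$-marked, so $v$ has at least $g$ children that are $a$-marked. The probability that none of them is selected is at most $(1-M^{-5})^g\leq\eps$. Suppose that one of them is selected. This child is also $a$-marked for $W\cap S$, so all leaves below $v$ belong to $C_a(W\cap S)\subseteq h_\ell(W\cap S)$. It follows that $v$ is $a$-marked for $W\cap h_\ell(W\cap S)$. The same is then true for the root, since $a_y=1$ for all $y>y(a)$.
\end{proof}

\section{The hard orientations}\label{sec:hard}
Let $T=2^m-1$. We call the numbers $1,\ldots,T$ \emph{checks} and arrange them in a complete binary search tree. The \emph{level} $\ell(t)$ of a check $t$ is $1$ at the leaves and increases up to $m$ at the root. Every check $t$ gets its own independent sample $S_t$ from Lemma~\ref{lem:containers}. In this section and the next one, the samples are fixed, and we only use that they are small.

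The ranking procedure walks down the search tree. Roughly speaking, a check rejects a tournament if its sample leads it to enough players with few wins. If the check accepts, we rank its players and move right. If it rejects, we move left, and the check becomes \emph{pending}. The players of a pending check are not ranked for now, since this would give the sample away. As the walk continues, we ask the pending checks again and again, with more and more lenient thresholds. As soon as one of them accepts, we stop and rank its players after all.

We now make this precise. A run will contain at most $K=3m$ tests, and we say that the $k$-th one takes place at \emph{time} $k$. The thresholds are built from
\[
  \Delta=2Mc,\qquad \alpha_\ell=\tfrac34N+\ell(2K+4)\Delta\quad(0\leq\ell\leq m),\qquad \theta_\ell=\tfrac12(\alpha_{\ell-1}+\alpha_\ell)\quad(1\leq\ell\leq m).
\]
Thus, $\alpha_{\ell-1}=\theta_\ell-(K+2)\Delta$ and $\alpha_\ell=\theta_\ell+(K+2)\Delta$. Since $m(2K+4)\leq6M^2$ and $M\geq64$, we have
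\begin{equation}\label{eq:room}
  \alpha_m+2mc\leq\tfrac34N+13M^3c<N.
\end{equation}
For a check $t$ of level $\ell$, a function $e$ that assigns a number to each player in $S_t$, and an integer $r$, we define the container
\begin{equation}\label{eq:H}
  H_t(e,r)=h_\ell\bigl(\{u\in S_t: e(u)\leq\theta_\ell+r\Delta\}\bigr).
\end{equation}
To \emph{rank a set} means to rank those of its players who are still unranked, in increasing order.

\begin{definition}\label{def:serve}
To \emph{serve} a check $t$, rank $S_t$; then, if $H_t(\rec,1)$ is small, also rank $H_t(\rec,-1)$. A set $W\subseteq P$ \emph{refutes} a check $t$ of level $\ell$ if $W\cap h_\ell(W\cap S_t)\in\W_{\ell-1}$.
\end{definition}

When several checks are served one after another, the players of the earlier ones take precedence. A check must therefore ignore games against all players who might get ranked before its own. For $E\subseteq P$, let $\win(u,E)$ be the number of games that $u$ wins against players outside of $E$.

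\begin{definition}\label{def:review}
Let $V$ be a tournament, $t_1,\ldots,t_q$ a list of checks, and $E_0\subseteq P$. The \emph{review} of this list from $E_0$ at time $k$ starts with $b_0=0$. For $i=1,\ldots,q$, writing $t=t_i$ and $\ell=\ell(t)$, it computes
\begin{align*}
  \sigma_i(u)&=\win(u,E_{i-1}\cup S_t)-b_{i-1},\\
  (E_i,b_i)&=\begin{cases}
     \bigl(E_{i-1}\cup S_t\cup H_t(\sigma_i,0),\ b_{i-1}\bigr), & \text{if $H_t(\sigma_i,0)$ is small},\\
     \bigl(E_{i-1}\cup S_t,\ b_{i-1}+c\bigr), & \text{otherwise},
  \end{cases}\\
  \tau_i(u)&=\win(u,E_i)-b_i,\\
  X_i&=H_t(\sigma_i,K+2-k),\\
  Y_i&=\{u\in H_t(\sigma_i,-k-1): \tau_i(u)\leq\theta_\ell-(k+1)\Delta\}.
\end{align*}
The check $t_i$ \emph{rejects} $V$ if $X_i$ is large or $Y_i\in\W_{\ell-1}$. Otherwise, it \emph{accepts} $V$.
\end{definition}

Here is the ranking procedure. We write $R$ for the set of players ranked so far, and $p_1<p_2<\cdots$ for the pending checks. We start at the root of the search tree, with $R=\emptyset$ and no pending checks. At a check $t$, we perform the following three tests in this order.

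\begin{description}
\item[Test A.] Review $p_1,p_2,\ldots$ from $R\cup S_t$. The test is passed if some pending check accepts. In this case, finish.
\item[Test B.] Review $t,p_1,p_2,\ldots$ from $R$. The test is passed if some pending check accepts (the verdict of $t$ is ignored). In this case, rank $S_t$ and finish.
\item[Test C.] Review $t$ alone from $R$. The test is passed if $t$ accepts. In this case, serve $t$ and move to its right child. Otherwise, $t$ becomes pending, and we move to its left child. If $t$ is a leaf, we finish instead of moving.
\end{description}
To \emph{finish} means to leave the search tree and do the following.
\begin{description}
\item[Step 1.] If there is a pending check, serve $p_1$, and let $W^*$ be the set of all players $u$ ranked so far with $\rec(u)\leq\alpha_{\ell(p_1)}$.
\item[Step 2.] If there is an index $i\geq2$ such that $W^*$ does not refute $p_i$, take the largest one, and serve $p_2,\ldots,p_i$ in this order.
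\item[Step 3.] Rank all remaining players.
\end{description}

Apart from Tests A, B and C, all decisions depend only on records of players who are already ranked. So this is indeed a ranking procedure in the sense of Definition~\ref{def:procedure}. The pending checks are the ones at which the walk has turned left. They are larger than the check at which we perform a test, and their levels satisfy $\ell(p_1)<\ell(p_2)<\cdots$.

By an \emph{estimate} of a player $u$ in $V$, we mean any of the following numbers: the total number $\win(u,\emptyset)$ of wins, a value $\sigma_i(u)$ or $\tau_i(u)$ from a review in the run of $V$, or the record $\rec(u)$, if $u$ is ranked before Step~3.

\begin{observation}\label{obs:estimates}
At most $2mc$ players are ranked before Step~3. If $V$ and $V'$ are close (or equal), then any estimate of $u$ in $V$ and any estimate of $u$ in $V'$ differ by at most $\Delta$. In particular, if $e$ and $e'$ consist of estimates in $V$ and $V'$, respectively, then
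\begin{equation}\label{eq:compare}
  H_t(e,r)\subseteq H_t(e',r')\qquad\text{for all integers } r<r'.
\end{equation}
\end{observation}

\begin{proof}
The walk visits at most $m$ checks. Each of them contributes at most $2c$ players to $R$, and at most $2c$ to the quantity $|E_i|+b_i$ in any given review. Every estimate thus lies between $\win(u,\emptyset)-2mc$ and $\win(u,\emptyset)$. Between close tournaments, $\win(u,\emptyset)$ changes by at most $2$, and $2mc+2\leq\Delta$. For (\ref{eq:compare}), we also use that $h_\ell$ is monotone.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $V$ and $V'$ be close (or equal), and let $t$ be a check of level $\ell$.
\begin{enumerate}
\item[(a)] If $t$ accepts $V$ in a review at time $k$, then $t$ accepts $V'$ in every review at a time $k'>k$ in which it takes part.
\item[(b)] Suppose that $W$ refutes $t$, and that every player in $W$ has an estimate of at most $\alpha_{\ell-1}$ in $V'$. Then $t$ rejects $V$ in every review in which it takes part.
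\item[(c)] If the run of $V$ finishes with a pending check, then $W^*\in\W_{\ell(p_1)}$, and $\phi(V)\neq\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the index $i$ from the data that a review computes for the check in question.

(a) The thresholds that define $X$ and $Y$ are lower by at least $\Delta$ at time $k'$ than at time $k$. By Observation~\ref{obs:estimates}, the sets $X$ and $Y$ for $V'$ are therefore contained in those for $V$.

(b) Consider a review of $V$ at time $k\leq K$. For $u\in W$, both $\sigma(u)$ and $\tau(u)$ are at most $\alpha_{\ell-1}+\Delta\leq\theta_\ell-(k+1)\Delta$. Hence, $Y$ contains $W\cap h_\ell(W\cap S_t)$, which is a member of $\W_{\ell-1}$.

(c) Let $t=p_1$. This check has rejected $V$ in its Test~C, at some time $k\geq1$, and we consider the sets $X$ and $Y$ of that review. All of $S_t$ is ranked in Step~1 or earlier, so $h_\ell(W^*\cap S_t)=H_t(\rec,K+2)$. If this set is large, then $W^*\in\W_\ell$ by Lemma~\ref{lem:containers}(ii). Otherwise, its subsets $X$ and $H_t(\rec,1)$ are small. The former means that $Y\in\W_{\ell-1}$. The latter means that Step~1 ranks $H_t(\rec,-1)$, and this set contains $Y$ by (\ref{eq:compare}). The players in $Y$ have records of at most $\theta_\ell-k\Delta\leq\alpha_\ell$. So $Y\subseteq W^*$, and again $W^*\in\W_\ell$.

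By Lemma~\ref{lem:containers}(i), there is a player $u\in W^*$. At least $N-2mc$ players are ranked after $u$, but $\rec(u)\leq\alpha_m<N-2mc$ by (\ref{eq:room}). Thus, $u$ loses against one of them, and this game is an upset.
\end{proof}

\section{Pinned tests}\label{sec:pinned}
We now show that Theorem~\ref{thm:procedure} applies to the procedure from the previous section.

\begin{theorem}\label{thm:pinned}
For every choice of the samples, all tests are pinned.
\end{theorem}

Throughout this section, we fix a test, together with $V$, $j$, $u$ and $w$ as in Definition~\ref{def:pinned}. The position of the test in the procedure determines its time $k$, the list $t_1,\ldots,t_q$ that it reviews, and the set $E_0$. Since $V$ passes and $\bar V=V\oplus\{j\}$ fails, some check $t_z$ in the list accepts $V$ and rejects $\bar V$. In Tests A and B, we can and do choose a pending check. We use the notation of Definition~\ref{def:review} for the review of $V$, and we add bars for the review of $\bar V$.

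The first lemma says that the review really counts the win of $u$ against $w$. This is where the penalties $b_i$ are needed.

\begin{lemma}\label{lem:counted}
At least one of the following holds.
\begin{enumerate}
\item[(I)] There is $i\leq z$ such that $u\in S_{t_i}$ and $w\notin E_{i-1}\cup S_{t_i}$.
\item[(II)] We have $u\in H_{t_z}(\sigma_z,-k-1)$ and $w\notin E_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that neither holds. We show by induction that for $0\leq i\leq z$,
\begin{equation}\label{eq:invariant}
  |\bar E_i\setminus E_i|+\bar b_i\leq b_i.
\end{equation}
This is clear for $i=0$. Assume it for $i-1$, and write $t=t_i$. For every $v\in S_t$, we have
\[
  \bar\sigma_i(v)\ \geq\ \overline{\win}(v,E_{i-1}\cup S_t)-|\bar E_{i-1}\setminus E_{i-1}|-\bar b_{i-1}
  \ \geq\ \overline{\win}(v,E_{i-1}\cup S_t)-b_{i-1}\ \geq\ \sigma_i(v).
\]
For the last step, note that the only win lost in going from $V$ to $\bar V$ is that of $u$ against $w$, and that (I) does not hold. It follows that
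\begin{equation}\label{eq:barH}
  H_t(\bar\sigma_i,r)\subseteq H_t(\sigma_i,r)\qquad\text{for all } r.
\end{equation}
If $H_t(\sigma_i,0)$ is small, then so is $H_t(\bar\sigma_i,0)$. Both penalties then stay the same, and $\bar E_i\setminus E_i\subseteq\bar E_{i-1}\setminus E_{i-1}$. Otherwise, the right-hand side of (\ref{eq:invariant}) grows by $c$, while the left-hand side grows by at most $c$. This completes the induction.

Using (\ref{eq:invariant}) for $i=z$, and that (II) does not hold, the same calculation gives $\bar\tau_z(v)\geq\tau_z(v)$ for all $v\in H_{t_z}(\sigma_z,-k-1)$. With (\ref{eq:barH}), we obtain $\bar X_z\subseteq X_z$ and $\bar Y_z\subseteq Y_z$. As $t_z$ accepts $V$, it also accepts $\bar V$, a contradiction.
\end{proof}

The second lemma says that all runs near $V$ continue in essentially the same way, whether or not they pass the test.

\begin{lemma}\label{lem:continue}
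Let $V'$ be close to $V$ and reach the test. After the test, the run of $V'$ first ranks a (possibly empty) subset of $E_0$ and then serves $t_1,\ldots,t_z$ in this order, ranking nobody else in between. The only exception is that after a Test~B, it may just rank $S_{t_1}$ instead of serving $t_1$; in this case, $z\geq2$.
\end{lemma}

\begin{proof}
We start with two facts about the run of $V'$. First, if it reaches a later Test~A or~B while $t_z$ is pending, then it passes that test, by Lemma~\ref{lem:basic}(a). Second, if it finishes while $t_z$ is pending, then it serves all pending checks up to and including $t_z$, in increasing order. This is clear if $t_z=p_1$. Otherwise, $\alpha_{\ell(p_1)}\leq\alpha_{\ell(t_z)-1}$. Since $t_z$ accepts $V$, Lemma~\ref{lem:basic}(b) shows that the set $W^*$ of $V'$ does not refute $t_z$, and Step~2 does what we claim.

Now let $t$ be the check at which our test is performed.

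In a Test~A, the list consists of the pending checks. If $V'$ passes, it finishes. If not, it passes the subsequent Test~B, ranks $S_t\subseteq E_0$, and finishes.

In a Test~B, we have $t_1=t$ and $z\geq2$. If $V'$ passes, it ranks $S_{t_1}$ and finishes; this is the exception. If not, then Test~C either serves $t_1$ or makes it the smallest pending check. After that, $V'$ finishes without ranking anybody else first, because $t$ is a leaf, or because it passes the next Test~A.

In a Test~C, we have $z=1$ and $t_1=t$. If $V'$ passes, it serves $t_1$. If not, $t_1$ becomes the smallest pending check, and $V'$ finishes as in the previous case.

In all cases in which $V'$ finishes, the second fact completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pinned}]
Let $V'$ be close to $V$ and reach the test, and let $\rec'$ denote the records in its run. We need to show that this run ranks $u$ before $w$.

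When the run serves $t_i$, $i\leq z$, it only ranks players from $E_i$. Indeed, we have $S_{t_i}\subseteq E_i$. If further players are ranked, then $H_{t_i}(\rec',1)$ is small, and (\ref{eq:compare}) gives
\[
  H_{t_i}(\rec',-1)\subseteq H_{t_i}(\sigma_i,0)\subseteq H_{t_i}(\rec',1).
\]
So the set in the middle is small and hence a part of $E_i$. Also, all players ranked before the test are in $E_0$.

Suppose that (I) of Lemma~\ref{lem:counted} holds, and consider the moment in Lemma~\ref{lem:continue} at which $S_{t_i}$ has just been ranked. All players ranked so far are in $E_{i-1}\cup S_{t_i}$. Thus, $u$ has been ranked, and $w$ has not.

Now suppose that (II) holds. Since $t_z$ accepts $V$, the set $X_z=H_{t_z}(\sigma_z,K+2-k)$ is small. As $K+2-k\geq2$, it contains $H_{t_z}(\rec',1)$. In serving $t_z$, the run therefore ranks $H_{t_z}(\rec',-1)$. This set contains $H_{t_z}(\sigma_z,-k-1)$ and hence $u$. All players ranked up to this point are in $E_z$, so $w$ is not among them.
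\end{proof}

\section{The lower bound}\label{sec:lower}
From now on, the samples are random. Let $\ans(V)=(\phi(V),f(V))$ be the answer to the evaluation of a vertex $V$. We first observe that a fixed tournament is unlikely to be accepted by a check whose sample is still random.

\begin{observation}\label{obs:generic}
For a tournament $V$, let $W_V=\{u\in P:\win(u,\emptyset)\leq\frac34N\}$. For every check $t$, the set $W_V$ refutes $t$ with probability at least $1-\eps$ over the choice of $S_t$. If it does, then $t$ rejects $V$ in every review in which it takes part.
\end{observation}

\begin{proof}
Any $x$ players together win at most $x(N-x)+\binom x2\leq x(N-x/2)$ games. If each of them wins more than $\frac34N$ games, then $x<N/2$. So $|W_V|\geq N/2$, and the statements follow from Lemma~\ref{lem:containers}(i) and~(iii), and from Lemma~\ref{lem:basic}(b).
\end{proof}

The next lemma makes precise that the samples are revealed one at a time. We set $\delta=2T\eps$.

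\begin{lemma}\label{lem:reveal}
For every $t\in[T]$, there is a function $\ans_t$ on the vertices that depends only on $S_1,\ldots,S_t$, such that for every fixed $V$ and all fixed $S_1,\ldots,S_{t-1}$,
\[
  \Pr[\ans(V)\neq\ans_t(V)]\leq\delta.
\]
Moreover, for every fixed $V$ and all fixed $S_1,\ldots,S_{T-1}$, the probability that $V$ is the global sink is at most $\delta$.
\end{lemma}

\begin{proof}
Let us call the checks $1,\ldots,t-1$ \emph{old} and the other ones \emph{new}. We modify the procedure by declaring that new checks reject in every review, and that they count as refuted in Step~2. Let $\ans_t(V)$ be the answer computed from the modified run of $V$. (It need not come from a USO.)

We claim that the modified run depends only on old samples until it begins to finish. The verdict of a check $t'$ in a review depends on $R$ and on samples of checks that are at most $t'$. This is because the lists are increasing, and because in Test~A, the current check is smaller than all pending ones. Furthermore, Tests B and C rank players of the current check only if this check or a larger one accepts, and then the current check is old. The claim follows by induction along the run. In particular, the old samples determine the final list $p_1<p_2<\cdots$ of pending checks.

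If this list is nonempty, then $p_1\leq t$. Indeed, if the run finishes after a Test~A or~B, then some pending check has accepted, so $p_1$ is old. Otherwise, the walk has completed a binary search, with its last left turn at $p_1$. Then $p_1=1$, or the last right turn was at $p_1-1$. In the latter case, $p_1-1$ has accepted and is old. As Step~2 only serves old checks, $\ans_t$ depends only on $S_1,\ldots,S_t$.

Now fix $V$ and the old samples. By Observation~\ref{obs:generic}, the set $W_V$ refutes all new checks, except with probability at most $T\eps$. If it does, then the actual and the modified run agree up to the end of Step~1, and if there is a pending check, we have $W^*\in\W_{\ell(p_1)}$ by Lemma~\ref{lem:basic}(c). The two runs can then differ only if there is a new check $p_i$, $i\geq2$, such that
\[
  W^*\in\W_{\ell(p_i)-1},\quad\text{but $W^*$ does not refute } p_i.
\]
Here we may take the set $W^*$ of the modified run. It is determined by the old samples and $S_{p_1}$, so it is independent of $S_{p_i}$. By Lemma~\ref{lem:containers}(iii), the displayed event has probability at most $\eps$ for each $i$. Altogether, the answers differ with probability at most $(T+m)\eps\leq\delta$.

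Finally, by Lemma~\ref{lem:basic}(c), the run of the global sink finishes with no pending check. It must therefore turn right at every check that it visits, and the last one of these is $T$. By Observation~\ref{obs:generic}, check $T$ accepts a fixed $V$ with probability at most $\eps$ over the choice of $S_T$.
\end{proof}

We can now prove the main theorem. For quantum algorithms, we use the hybrid argument of Bennett, Bernstein, Brassard and Vazirani~\cite{BBBV97}, in the form in which it is applied to secrets that are revealed in sequence; see for example~\cite{GKNS21}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $n=\binom N2$, with $N$ as in (\ref{eq:parameters}). Statement (i) and the claim that $f$ increases along edges follow from Theorems~\ref{thm:procedure} and~\ref{thm:pinned}.

Consider an algorithm that makes $T-1$ evaluations. It suffices to treat quantum algorithms, as they can simulate randomized ones. An evaluation is the unitary map $O:|V,y\rangle\mapsto|V,y\oplus\ans(V)\rangle$, for a fixed binary encoding of the answers. Let $O_t$ be the same map with $\ans_t$ in place of $\ans$. Let $\psi$ be the final state of the algorithm.

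We compare this with the execution in which the $t$-th evaluation is answered by $O_t$, for all $t$. In that execution, let $\psi_t$ be the state just before the $t$-th evaluation, and let $\psi_T$ be the final state. The state $\psi_t$ depends only on $S_1,\ldots,S_{t-1}$. Let $\Pi$ be the projection onto the states whose output is the global sink. The maps $O$ and $O_t$ agree on all basis states with $\ans(V)=\ans_t(V)$, so Lemma~\ref{lem:reveal} yields
\[
  \Ex\|(O-O_t)\psi_t\|^2\leq4\delta\quad(t<T),\qquad\Ex\|\Pi\psi_T\|^2\leq\delta.
\]
Replacing the evaluations one by one shows that $\|\psi-\psi_T\|\leq\sum_{t<T}\|(O-O_t)\psi_t\|$. By Minkowski's inequality, the success probability is
\[
  \Ex\|\Pi\psi\|^2\leq\bigl(\sqrt\delta+2(T-1)\sqrt\delta\bigr)^2\leq4T^2\delta=8T^3\eps\leq(2/e)^{3M}.
\]

For general $n$, we choose $d=\lfloor\sqrt{(\log n)/24}\rfloor$, so that $n_0=\binom N2<2^{24d^2}\leq n$. We extend the outmap and the objective function by
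\[
  V\mapsto\phi(V\cap[n_0])\cup(V\setminus[n_0]),\qquad V\mapsto f(V\cap[n_0])-|V\setminus[n_0]|.
\]
This adds only isolated vertices to the full L-graphs, and the objective function still increases along edges. Lemma~\ref{lem:reveal} and the argument above carry over unchanged. Since $\sqrt{24}<5$, we have
\[
  T-1=2^{2^d-1}-2\ \geq\ 2^{2^{\frac15\sqrt{\log n}}}
\]
for all sufficiently large $n$, and $(2/e)^{3M}$ tends to $0$.
\end{proof}

\section{Outlook}\label{sec:outlook}
The main question left open is whether randomized algorithms need $2^{n^{\Omega(1)}}$ evaluations. In our construction, the loss occurs in one place. Every level moves the thresholds by more than the number $c$ of players that a check may inspect, so $N/c$ has to be polynomial in $m$. The tree in Lemma~\ref{lem:containers} then needs a degree that is polynomial in $m$ at each of its roughly $\log m$ heights. A version with constant degree would give a stretched exponential bound. We do not know whether there is such a version, or whether the loss points to an algorithm with $2^{n^{o(1)}}$ evaluations.

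As for property~L, Theorem~\ref{thm:main} limits what it can achieve, but a more modest speedup remains possible. We also do not claim that our orientations are D-cubes, or that they satisfy the Holt--Klee property, the other combinatorial property of all D-cubes that is discussed in~\cite{GGL20}. It would be interesting to know whether the lower bound survives when the Holt--Klee property is required as well.

\end{document}
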